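\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{assum}[thm]{Assumption}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\N{\mathbb N}
\newcommand\Hu{\mathcal H}
\newcommand\cA{\mathcal A}
\newcommand\cB{\mathcal B}
\newcommand\cC{\mathcal C}
\newcommand\cD{\mathcal D}
\newcommand\cG{\mathcal G}
\newcommand\cL{\mathcal L}
\newcommand\cR{\mathcal R}
\newcommand\St{\mathrm{St}}
\newcommand\jx{\langle x\rangle}
\newcommand\bd{\mathbf d}
\DeclareMathOperator\im{Im}
\DeclareMathOperator\re{Re}

\title[Weak turbulence outside two obstacles]{On weak turbulence and shadowing for critical nonlinear waves outside two obstacles}
\author{Claude}
\date{Autonomous unpublished manuscript}

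\begin{document}

\begin{abstract}
We study the defocusing energy-critical wave equation outside two obstacles in dimension three. Its solutions scatter when the obstacles are two balls. We show that for almost every configuration in which a ray bouncing between the obstacles is stable, there are solutions of arbitrarily small or large energy which do not scatter. Their energy stays near the ray and moves to frequencies of order $(t/\log t)^{1/6}$, and their Sobolev norms slightly above the energy grow at the corresponding rate. The cascade is driven by radiation damping.

The proof uses a second result, which holds whatever the trapping between the obstacles: a sufficiently accurate approximate solution of small amplitude is followed by an exact solution for all positive times. No stability of the approximate solution is needed.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

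\section{Introduction}

Let $\Theta\subset\R^3$ be a smooth compact obstacle and $\Omega:=\R^3\setminus\Theta$. This paper concerns the real solutions of
\begin{equation}\label{NLW}\tag{NLW$_\Omega$}
\partial_t^2u-\Delta u+u^5=0\ \text{ in }\Omega,\qquad u=0\ \text{ on }\partial\Omega,
\end{equation}
with $\vec u:=(u,\partial_tu)$ in $\Hu:=\dot H^1_0\times L^2(\Omega)$. They are global \cite{BLP}, and they conserve
$$
\mathscr E(\vec u):=\int_\Omega\tfrac12|\nabla_{t,x}u|^2+\tfrac16u^6\,dx .
$$
A solution \emph{scatters} if it approaches in $\Hu$, as $t\to+\infty$, a solution of the linear Dirichlet problem. When $\Omega$ is connected, the local energy of every linear solution tends to zero, whatever the shape of $\Theta$ \cite{LP}. The same is then true of every solution which scatters.

All solutions scatter in $\R^3$ \cite{BS,BG}, outside star-shaped obstacles \cite{BSS}, and outside some more general non-trapping ones \cite{AS}. Lafontaine and Laurent \cite{LL} recently obtained the first such result with a trapped ray. They proved scattering outside two strictly convex obstacles satisfying a symmetry condition, and gave a concentration-compactness theorem under weak trapping. In their setting the trapped ray is unstable.

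When the ray is stable, global Strichartz estimates fail. This does not decide whether solutions scatter, since every linear wave still escapes in the end. Waves of higher frequency escape more slowly, so the question is whether the nonlinearity can raise the frequency of a fixed amount of energy for ever. A cascade of this type was observed numerically, on finite time intervals, for a spacetime with stable trapping \cite{BCPS}. We prove that it occurs outside two obstacles, and we compute its speed.

\begin{assum}[Two non-trapping obstacles]\label{A1}
We have $\Theta=\Theta_0\cup\Theta_1$, where the convex hulls of $\Theta_0$ and $\Theta_1$ are disjoint. Each $\Theta_i$, taken alone, has a connected complement and is non-trapping (for instance, star-shaped).
\end{assum}

Suppose that a segment $\cR\subset\overline\Omega$ joins $\Theta_0$ to $\Theta_1$, and meets $\partial\Omega$ only at its endpoints, normally. The equation is invariant under similarities. So we can write $x=(y,z)\in\R^2\times\R$ and assume that $\cR=\{0\}\times[0,\pi]$ and that, near $\cR$,
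$$
\Omega=\{\psi_0(y)<z<\pi-\psi_1(y)\},\qquad\psi_j(y)=\tfrac12y\cdot K_jy+O(|y|^3).
$$
The linearized return map of $\cR$ is $\mathsf P=\mathsf R_0\mathsf T\mathsf R_1\mathsf T$, where $\mathsf T(y,\xi)=(y+\pi\xi,\xi)$ and $\mathsf R_j(y,\xi)=(y,\xi-2K_jy)$. The ray is \emph{elliptic} if $\mathsf P$ has four distinct eigenvalues $e^{\pm2\pi i\beta_1}$, $e^{\pm2\pi i\beta_2}$ of modulus one. This is an open condition. It holds if $K_0=K_1=\operatorname{diag}(k_1,k_2)$ with $0<k_1<k_2<1/\pi$, in which case $\cos\pi\beta_j=1-\pi k_j$.

\begin{assum}[Stable ray]\label{A2}
The ray $\cR$ is elliptic, and there is $C>0$ such that $\operatorname{dist}(q\cdot\beta,\Z)\ge C^{-1}|q|^{-C}$ for all $q\in\Z^2\setminus\{0\}$.
\end{assum}

Such a ray carries quasimodes, indexed by a large integer $n$ and by $q\in\N^2$, with frequencies
\begin{equation}\label{freq}
\omega_{n,q}=n+\gamma+q\cdot\beta+P(q)n^{-1}+O(n^{-2})
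\end{equation}
(Lemma \ref{quasi}). The real numbers $P(q)$ depend only on the $4$-jets of $\psi_0,\psi_1$ at $0$.

\begin{assum}[Non-resonance]\label{A3}
We have $P(0,0)\ne0$, and $P(j,j)/P(0,0)\notin\mathbb Q(\sqrt5)$ for $j\ge1$.
\end{assum}

Let $D:=\sqrt{-\Delta}$ with Dirichlet condition, and $\|\vec u\|_{\Hu^\sigma}:=\|\langle D\rangle^\sigma\vec u\|_\Hu$. At high frequency this is the norm of $H^{1+\sigma}\times H^\sigma$. The first main result reads as follows.

\begin{thm}[Infinite cascade]\label{main}
Under Assumptions \ref{A1}, \ref{A2} and \ref{A3}, there is $\sigma_0>0$ with the following property. For all $E>0$ and $\varepsilon>0$, \eqref{NLW} has a solution with $|\mathscr E(\vec u)-E|\le\varepsilon$ such that, as $t\to+\infty$:
\begin{enumerate}
\item $\frac12\int_{\mathcal V\cap\Omega}|\nabla_{t,x}u(t)|^2\,dx\to E$ for every bounded neighborhood $\mathcal V$ of $\cR$;
\item $\vec u(t)\rightharpoonup0$ in $\Hu$;
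\item $\vec u(t)\in\Hu^{\sigma_0}$ for all $t\ge0$, and $\|\vec u(t)\|_{\Hu^\sigma}\approx(t/\log t)^{\sigma/6}$ for $0\le\sigma\le\sigma_0$.
\end{enumerate}
In particular, $u$ does not scatter.
\end{thm}

Assumptions \ref{A2} and \ref{A3} hold for almost every pair of $4$-jets with an elliptic ray (Proposition \ref{generic}). Thus the obstacles need not be designed for the purpose, and no hypothesis is made on their other trapped rays. Examples exist arbitrarily close, in $C^{1,\alpha}$ for $\alpha<1$, to any pair of disjoint strictly convex obstacles (Proposition \ref{examples}). The scattering theorem of \cite{LL} is therefore unstable in these topologies, even for small data.

The mechanism is the following. Take quasimodes whose indices $n_k$ are the Fibonacci numbers. Three consecutive ones are almost in resonance, since $n_k+n_{k+1}=n_{k+2}$, and the mismatch of their frequencies tends to $\gamma\neq0$. A wave of this bounded frequency is not trapped. So a quantum of mode $k$ and a quantum of mode $k+1$ can merge into a quantum of mode $k+2$, while a negligible amount of energy is radiated. The process is irreversible, and it stops when mode $k$ is empty, after a time of order $n_k^6\log n_k$. It then starts again with the next three modes.

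This produces an approximate solution of any polynomial accuracy. We have no stability estimate for it on these time scales. The second main result makes such an estimate unnecessary. We fix $R\ge10$ such that $\Theta\subset B(0,R-5)$.

\begin{thm}[Shadowing]\label{shadow}
Under Assumption \ref{A1}, there are $M,\eta,\sigma_0,T_0>0$ with the following property. Let $T\ge T_0$, and let $U\in C^\infty([0,\infty)\times\overline\Omega)$ be real and vanish on $\partial\Omega$ and for $|x|\ge t+R$. Set $g:=\partial_t^2U-\Delta U+U^5$ and $\mathsf w:=T+|t-|x||$, and assume that
\begin{equation}\label{hyp}
U^4+|\partial_t(U^4)|\le\eta\jx^{-4},\qquad|\partial_tU|\le\mathsf w\jx^{-1},\qquad|g|+|\partial_tg|\le\mathsf w^{-M}\jx^{-3}.
\end{equation}
Then \eqref{NLW} has a solution $u$ such that
$$
\sup_{t\ge0}\|\vec u(t)-\vec U(t)\|_{\Hu^{\sigma_0}}\le T^{-1},\qquad\nabla_{t,x}(u-U)(t)\to0\ \text{ in }L^2_{\rm loc}(\overline\Omega)\text{ as }t\to+\infty .
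$$
\end{thm}

The proof uses the nonlinearity as a control. Consider a small free wave which concentrates at a point between the obstacles and travels along lines that miss them. Seen from larger scales, its fifth power is a point source of either sign. Many such waves reproduce any small source, and in particular one that cancels the instabilities of $U$. They leave a remainder at a much higher frequency. This remainder is harmless because we solve from $t=+\infty$, and the frequency of the cascade decreases in that direction.

Several ingredients come from earlier work. Quasimodes along stable rays go back to \cite{BB,Ral}. Radiation damping through a nonlinear Fermi golden rule is due to Sigal \cite{Sig} and to Soffer and Weinstein \cite{SW}. The expansion of Section \ref{s:cascade} is an instance of the parameterization method \cite{CFL}. That damping can favor a cascade was shown for Szeg\H o equations, see \cite{GGH}. Nonlinear terms serve as controls in Coron's return method \cite{Cor}, and as artificial point sources in \cite{KLU}.

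Part (3) of Theorem \ref{main} is related to Bourgain's question on unbounded Sobolev norms \cite{Bou}. For Schr\"odinger and half-wave equations, see \cite{CKSTT,HPTV} and the recent preprints \cite{Ch1,Ch2}. For wave equations with stable trapping, Keir \cite{Keir} proved slow linear decay and conjectured a nonlinear instability. The closest rigorous result is that of Kehle and Moschidis \cite{KM}, who obtain arbitrarily large, but finite, norm inflation for a quasilinear equation on Schwarzschild--AdS.

Our results have the following limits. The exponent $\sigma_0$ is small, and we do not obtain smooth data. The solutions are special, and we claim nothing about generic ones. The conjecture stated in \cite{LL}, that scattering holds outside every non-trapping obstacle, is not settled here.

\subsection*{Structure of the paper}
Section \ref{s:prel} collects linear estimates. Section \ref{s:beams} solves Helmholtz equations with sources concentrated on $\cR$, and Section \ref{s:cascade} builds the approximate cascade. Section \ref{s:point} turns concentrating waves into sources. Theorem \ref{shadow} is proved in Section \ref{s:shadow}, and Theorem \ref{main} in Section \ref{s:main}. Section \ref{s:geo} discusses the assumptions.

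\section{Preliminaries}\label{s:prel}

\subsection{Notations}
We write $\Box:=\partial_t^2-\Delta$ and $L^pL^q:=L^p([0,\infty),L^q(\Omega))$, and we set
$$
\|v\|_\St:=\|\nabla_{t,x}v\|_{L^\infty L^2}+\|v\|_{L^4L^{12}},\qquad\Gamma(b):=\{t\ge0,\ x\in\overline\Omega,\ t-|x|\le b\}.
$$
For functions with values in $\dot H^1_0$, this norm controls $L^\infty L^6$ and $L^5L^{10}$. We use the operators
$$
\cG F(t):=\int_t^\infty\frac{\sin((t'-t)D)}{D}F(t')\,dt',\qquad JF(t):=\int_0^\infty e^{-\tau}F(t+\tau)\,d\tau .
$$
They satisfy $\Box\cG F=F$ and $(1-\partial_t)JF=F$. They commute with each other and with the shifts $F\mapsto F(\cdot+\tau)$, $\tau\ge0$. Both preserve the property of being supported in $\Gamma(b)$; for $\cG$ this is finite speed of propagation.

\subsection{Known linear estimates}
\begin{enumerate}
\item[(L1)] On time intervals of length one, $\|v\|_{L^4L^{12}}\lesssim\|\vec v\|_{L^\infty\Hu}+\|\Box v\|_{L^1L^2}$ for Dirichlet solutions \cite[Theorem 1.1 and the remarks following it]{BSS}. In $\R^3$ this holds on any interval. If $F$ is supported in $\Gamma(b)$ with $b\ge R$, then $\cG F$ vanishes near $\Theta$ for $t\ge2b$. Therefore
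\begin{equation}\label{stri}
\|\cG F\|_\St\lesssim b\,\|F\|_{L^1L^2}.
\end{equation}
\item[(L2)] The analog $\cG_{\R^3}$ of $\cG$ in $\R^3$ satisfies the local energy estimate (see e.g.\ \cite{MetS})
$$\|\jx^{-1}\nabla\cG_{\R^3}F\|_{L^2L^2}+\|\jx^{-2}\cG_{\R^3}F\|_{L^2L^2}\lesssim\|\jx F\|_{L^2L^2}.$$
\item[(L3)] Outside a non-trapping obstacle of $\R^3$, the local energy decays exponentially for data supported in a fixed ball \cite{MRS,MS}. Hence the analog $\cG_i$ of $\cG$ in $\R^3\setminus\Theta_i$ is bounded from $L^2L^2$, for sources supported in $B(0,R)$, to $L^2H^1(B(0,R))$.
\item[(L4)] For real $\tau\ne0$, let $G_\tau$ be the inverse of $-\Delta-\tau^2$ in $\Omega$ with Dirichlet condition and behavior $w_\infty(x/|x|)e^{i\tau|x|}/|x|$ at infinity. It maps $\jx^{-1}L^2$ to $H^2_{\rm loc}(\overline\Omega)$, locally uniformly in $\tau$. For $\tau>0$, the kernel of $\im G_\tau$ is smooth on $\overline\Omega\times\overline\Omega$ and continuous in $\tau$. If $\mu$ is a real measure with compact support, then $G_\tau\mu\in L^2_{\rm loc}$ and $\langle\im G_\tau\mu,\mu\rangle=\tau\|w_\infty\|^2_{L^2(\mathbb S^2)}$. If $w_\infty=0$, then $G_\tau\mu$ vanishes near infinity, by Rellich's theorem. See \cite[Chapter 9]{Tay}.
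\end{enumerate}

\subsection{A weak norm}
A \emph{test function} is a function $\varphi\in L^\infty(\R,H^1_0(\Omega))$ which vanishes for $t\le0$ and satisfies
$$\|\nabla_{t,x}\varphi\|_{L^\infty(\R,L^2)}+\|\nabla_{t,x}^2\varphi\|_{L^\infty(\R,L^2)}\le1 .$$
By the inequalities of Sobolev and Agmon, test functions extended by zero are uniformly bounded in $L^\infty L^6$ and in $C^{0,1/2}(\R^4)$. We set $\|H\|_*:=\sup_\varphi|\iint H\varphi|$. This norm is controlled by those of $L^1L^1$ and of $L^1L^{6/5}$.

\begin{lem}\label{weak}
If $H\in L^1L^2$, then $\|J\cG H\|_{L^\infty L^2}\lesssim\|H\|_*$.
\end{lem}
\begin{proof}
Let $t_0\ge0$ and $\psi\in C_c^\infty(\Omega)$. Then $\int J\cG H(t_0)\psi=\iint H\varphi$, where $\varphi$ vanishes for $t\le t_0$ and solves the Dirichlet problem $\Box\varphi=e^{t_0-t}\psi$ for $t>t_0$ with zero Cauchy data. We have $\varphi\in L^\infty L^2$, because $\psi\in\dot H^{-1}$. The energy estimates for $\varphi$ and $\partial_t\varphi$ bound $\nabla_{t,x}\varphi$, $\nabla_{t,x}\partial_t\varphi$ and $\Delta\varphi$ in $L^\infty L^2$ by $C\|\psi\|_{L^2}$. By elliptic regularity, $\varphi/(C\|\psi\|_{L^2})$ is a test function.
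\end{proof}

\subsection{Decoupling the obstacles}
The next lemma says that a source placed away from the convex hulls restores local energy decay.

\begin{lem}\label{control}
There are a compact set $K\subset B(0,R-4)$, disjoint from both convex hulls, and a linear operator $\cC$ commuting with $J$, with the following property. If $A\in L^1L^2$ is supported in $\Gamma(b)$, then $\cC A\in L^\infty L^2$ is supported in $\Gamma(b)\cap\{x\in K\}$, and
$$
\|m\,\cC A\|_{L^2L^2}+\|m\jx^{-2}\cG(A+\cC A)\|_{L^2L^2}\le C\|m\jx A\|_{L^2L^2}
$$
for every positive nondecreasing $C^1$ function $m$ of $t-|x|$. The constant depends only on $\Omega$.
\end{lem}
\begin{proof}
Take $\chi_0,\chi_1\in C_c^\infty(B(0,R-4))$ with disjoint supports, with $\chi_i=1$ near the convex hull of $\Theta_i$. Extend $A$ by zero, and set $v_i:=\cG_i(\mathbf 1_{\operatorname{supp}\chi_i}A)$, $v_2:=\cG_{\R^3}A$ and
$$
v:=\chi_0v_0+\chi_1v_1+(1-\chi_0-\chi_1)v_2,\qquad\cC A:=\sum_{i=0,1}[\Delta,\chi_i](v_2-v_i).
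$$
Then $\Box v=A+\cC A$, $v$ vanishes on $\partial\Omega$, and its energy tends to zero at $+\infty$. So $v=\cG(A+\cC A)$. For $m=1$, the estimate follows from (L2) and (L3). By finite speed of propagation, the restrictions of $v$ and $\cC A$ to $\{t-|x|>b'\}$ depend only on the restriction of $A$ to this set. This gives the statement on supports, and the estimate for the weights $\mathbf 1_{t-|x|>b'}$. Squaring and integrating against $d(m^2)(b')$ gives the general case.
\end{proof}

\section{Waves concentrated on the stable ray}\label{s:beams}

In Sections \ref{s:beams} and \ref{s:cascade}, functions depend on a large parameter $\lambda$, and all bounds are uniform in $\lambda$.

\subsection{Classes of functions}
Fix a small $r_0>0$. Let $\cA$ be the class of functions on $\R^2\times[-1,\pi+1]$, supported in $|y|\le r_0$, such that
$$
|\partial^\alpha a(y,z)|\le C_{\alpha,N}\lambda^{|\alpha|/2}\langle\lambda^{1/2}y\rangle^{-N}\quad\text{for all }\alpha,N .
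$$
We view them as functions on $\overline\Omega$, by restricting them to the tube $\{\psi_0\le z\le\pi-\psi_1\}$ and extending by zero. An element of $\bigcap_N\lambda^{-N}\cA$ is \emph{negligible}. Cut-offs in $y$, which produce negligible errors, are left implicit.

We are given a set of \emph{wave numbers}. These are integers of size $O(\lambda)$, forming a symmetric set which contains $0$, and any two of them are equal or at distance $\gtrsim\lambda$. The class $\cB$ consists of the sums $\sum e^{i\kappa z}a_\kappa$ over the wave numbers $\kappa$, with $a_\kappa\in\cA$.

The class $\cL$ consists of the functions $w$ on $\overline\Omega$ such that:
\begin{itemize}
\item $|\partial^\alpha w|\le C_\alpha\lambda^{|\alpha|/2}$, and $w$ is bounded in $C^\infty$ on compact subsets of $\overline\Omega\setminus\cR$;
\item $|x|w$ is bounded in $C^\infty$ as a function of $(1/|x|,x/|x|)\in[0,1/R]\times\mathbb S^2$.
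\end{itemize}
The class $\cL'$ is defined with $|x|^3w$ in place of $|x|w$. We have $\cA\subset\cL'\subset\cL$ and $\cL\cdot\cL\cdot\cL\subset\cL'$. Extending functions across $\partial\Omega$, we also have $\cL\cdot\cB\subset\cB$.

\subsection{The model problem}
Let $\tau\approx\lambda$ and $Y:=\tau^{1/2}y$. For $u=\sum_\pm e^{\pm i\tau z}b_\pm(Y,z)$,
\begin{equation}\label{parax}
(-\Delta-\tau^2)u=-\tau\sum_\pm e^{\pm i\tau z}\big(\pm2i\partial_z+\Delta_Y+\tau^{-1}\partial_z^2\big)b_\pm .
\end{equation}
Set $L_j:=e^{iY\cdot K_jY/2}$ and $\varsigma:=e^{2\pi i\tau}$. To leading order, the Dirichlet problem becomes
\begin{equation}\label{model}
\begin{gathered}
(\pm2i\partial_z+\Delta_Y)b_\pm=f_\pm,\\
(L_0b_++L_0^{-1}b_-)|_{z=0}=g_0,\qquad(\varsigma L_1^{-1}b_++L_1b_-)|_{z=\pi}=g_1 .
\end{gathered}
\end{equation}
By Duhamel's formula, \eqref{model} reduces to an equation $(1-\varsigma\mathcal M)\xi=\xi_0$ for $\xi=L_0b_+|_{z=0}$. Here $\xi_0$ is a Schwartz function if the data are, and
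$$
\mathcal M:=L_0^{-1}e^{i\pi\Delta_Y/2}L_1^{-2}e^{i\pi\Delta_Y/2}L_0^{-1}.
$$
This is a metaplectic operator associated with a conjugate of $\mathsf P$, hence with a conjugate of a product of two rotations. For a suitable choice of the signs of $\beta_1,\beta_2$, it is therefore conjugate, by a metaplectic operator, to $\pm\exp(-\pi i\sum_j\beta_j(Y_j^2-\partial_{Y_j}^2))$ \cite[Chapter 4]{Fol}. So $\mathcal M$ has an orthonormal basis of eigenfunctions $h_q$, $q\in\N^2$, with
\begin{equation}\label{gamma}
\mathcal Mh_q=e^{-2\pi i(\gamma+q\cdot\beta)}h_q,\qquad2\gamma\equiv\beta_1+\beta_2\pmod1,
\end{equation}
and a function is Schwartz if and only if its coefficients in this basis decay rapidly.

The eigenvalues are simple and $\overline{\mathcal M}=\mathcal M^{-1}$, so the $h_q$ can be taken real. Then $h_0$ is a positive Gaussian, and $h_{(1,0)}/h_0$ and $h_{(0,1)}/h_0$ are real linear forms. In the corresponding linear coordinates $Y'$, the $h_q$ are the usual Hermite functions, up to a constant factor. We set $A_q:=e^{iz\Delta_Y/2}L_0^{-1}h_q$. In particular
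\begin{equation}\label{gauss}
A_0=p(z)e^{-i\vartheta(z)}e^{iY\cdot\Xi(z)Y/2},\qquad p>0,\quad\im\Xi>0,\quad\vartheta(0)=0 .
\end{equation}
Since $\gamma$ is only defined modulo one, we can require $\gamma>\max(0,\vartheta'(0))$.

Now let $\varsigma=e^{2\pi i(\gamma+q\cdot\beta)}$ with $q\in\Z^2$. By Assumption \ref{A2}, the nonzero eigenvalues of $1-\varsigma\mathcal M$ are bounded below by a negative power of their index. If $q\notin\N^2$, then \eqref{model} is therefore uniquely solvable in functions which are Schwartz in $Y$, with continuous dependence on the data. If $q\in\N^2$, the kernel is spanned by $b^q:=(A_q,-\overline{A_q})$, and the range has codimension one. When $g_1=0$, Green's formula gives
\begin{equation}\label{green}
\sum_\pm\int_0^\pi\langle f_\pm,b^q_\pm\rangle\,dz=-2i\langle g_0,h_q\rangle .
\end{equation}
Thus $(f,g)=(b^q,0)$ is not in the range, and \eqref{model} becomes solvable after subtracting a unique multiple of $b^q$ from $f$.

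\subsection{Quasimodes}
\begin{lem}\label{quasi}
Fix $q\in\N^2$. For $n\approx\lambda$ there are $\omega_{n,q}>0$ satisfying \eqref{freq} and a real function $\phi_{n,q}$, vanishing on $\partial\Omega$, such that $(-\Delta-\omega_{n,q}^2)\phi_{n,q}$ is negligible, $2\omega_{n,q}^2\|\phi_{n,q}\|_{L^2}^2=1$, and
$$
\phi_{n,q}\in c\,n^{-1/2}\im\big[e^{i\omega_{n,q}z}A_q(\omega_{n,q}^{1/2}y,z)\big]+\lambda^{-1}\cB .
$$
Here $c>0$ is a constant and the wave numbers are $0,\pm n$. The number $P(q)$ depends only on the $4$-jets of $\psi_0,\psi_1$. Adding a homogeneous quartic polynomial $\Pi$ to $\psi_0$ adds $\pi^{-1}\int\Pi h_q^2\,dY$ to $P(q)$.
\end{lem}
\begin{proof}
Let $\tau=n+\gamma+q\cdot\beta$ and $\epsilon=\tau^{-1/2}$. We solve $(-\Delta-\tau^2-\mu)u=0$, that is
$$(\pm2i\partial_z+\Delta_Y)b_\pm=-\epsilon^2(\partial_z^2+\mu)b_\pm,$$
in formal series $b=b^q+\sum_{j\ge1}\epsilon^jb^{(j)}$ and $\mu=\sum_{j\ge-1}\epsilon^j\mu_j$, with $b^{(j)}\perp b^q$. The boundary condition on the first obstacle is
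$$\sum_\pm e^{\pm i\psi_0(\epsilon Y)/\epsilon^2}b_\pm(Y,\psi_0(\epsilon Y))=0,$$
and the second one is similar. After Taylor expansion, $b^{(j)}$ solves a problem \eqref{model} which does not depend on $n$. Its source is $-\mu_{j-2}b^q$ plus known terms. This determines $\mu_{j-2}$ and $b^{(j)}$ uniquely.

The problem is invariant under $(\epsilon,Y)\mapsto(-\epsilon,-Y)$, and $h_q$ is even or odd. So $\mu_j=0$ for odd $j$. We sum the series asymptotically and remove the negligible boundary values. Pairing the equation with $\bar u$ shows that the $\mu_j$ are real, so we can take $\mu$ real. Then $\phi_{n,q}$ is the normalized imaginary part of $u$, and $\omega_{n,q}^2=\tau^2+\mu$. This gives \eqref{freq} with $P(q)=\mu_0/2$, which involves only the $4$-jets.

Adding $\Pi$ leaves $b^{(1)}$ unchanged, and adds $-2i\Pi h_q$ to the datum $g_0$ of $b^{(2)}$. By \eqref{green}, this changes $2\pi\mu_0$ by $4\int\Pi h_q^2$.
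\end{proof}

\subsection{Sources of high frequency}
\begin{lem}\label{high}
Fix $j\in\Z$ and let $q=(j,j)$. Let $\tau=n+\gamma+q\cdot\beta+O(\lambda^{-1})$, where $n\approx\lambda$ is an integer at bounded distance from a wave number, and let $f\in\cB$.
\begin{enumerate}
\item If $j<0$, or if $j\ge0$ and $|\tau^2-\omega_{n,q}^2|\gtrsim1$, there is $u\in\cB$ such that $(-\Delta-\tau^2)u-f$ is negligible.
\item If $j=0$ and $\tau=\omega_{n,0}$, the same holds with $f$ replaced by $f-\phi_{n,0}\int f\phi_{n,0}/\int\phi_{n,0}^2$.
\end{enumerate}
In both cases $u$ vanishes on $\partial\Omega$, and it can be taken real if $f$ is.
\end{lem}
\begin{proof}
Write $\phi=\phi_{n,q}$ if $j\ge0$ and $\phi=0$ otherwise. Take a source $F\in\lambda\cB$, and boundary data which are bounded Schwartz functions of $Y$. We claim that there are $u\in\cB$ and $c=O(\lambda^{3/2})$ which solve $(-\Delta-\tau^2)u=F-c\phi$ with these data, up to errors of the same type multiplied by $\lambda^{-1/2}$.

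Consider first a term $\lambda e^{i\kappa z}a$ of $F$ with $||\kappa|-\tau|\gtrsim\lambda$. We take $u=\lambda e^{i\kappa z}a/(\kappa^2-\tau^2)$. The remainder is in $\lambda^{1/2}\cB$, and the boundary values are of order $\lambda^{-1}$.

The other terms can be written $-\tau e^{\pm i\tau z}f_\pm$ with $f_\pm\in\cA$. We solve \eqref{model} with $\varsigma=e^{2\pi i(\gamma+q\cdot\beta)}=e^{2\pi i\tau}+O(\lambda^{-1})$. If $j\ge0$, we first subtract a bounded multiple of $b^q$ from the source; by Lemma \ref{quasi}, this amounts to subtracting $c\phi$ from $F$, modulo $\lambda^{1/2}\cB$. The equation shows that $b_\pm$ and $\partial_zb_\pm$ belong to $\cA$. Hence the term $\partial_z^2b_\pm$ in \eqref{parax} is in $\lambda^{1/2}\cA$. Moreover $\psi_j(y)=O(\lambda^{-1}|Y|^2)$ and $\tau\psi_j(y)=\frac12Y\cdot K_jY+O(\lambda^{-1/2}|Y|^3)$, so the boundary errors are of order $\lambda^{-1/2}$. This proves the claim.

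Iterating and summing asymptotically, we get $u\in\lambda^{-1}\cB$ vanishing on $\partial\Omega$ and $c=O(\lambda^{1/2})$ such that $(-\Delta-\tau^2)u-f+c\phi$ is negligible. In case (1) with $j\ge0$, we add $c\phi/(\omega_{n,q}^2-\tau^2)\in\cB$ to $u$. In case (2), pairing with $\phi$ identifies $c$. For real $f$ we take real parts.
\end{proof}

\subsection{Sources of bounded frequency}
Fix a smooth function $\varrho\ge0$, equal to $0$ for $|x|\le R-3$ and to $|x|-R+2$ for $|x|\ge R-1$. Set
$$
B:=2\nabla\varrho\cdot\nabla+\Delta\varrho,\qquad P_\tau:=e^{-i\tau\varrho}(-\Delta-\tau^2)e^{i\tau\varrho}=-\Delta-i\tau B-(1-|\nabla\varrho|^2)\tau^2 .
$$
For large $r=|x|$ we have $B=2r^{-1}\partial_rr$. Hence $B\cL\subset\cL'$.

\begin{lem}\label{low}
Let $\tau$ stay in a compact subset of $\R\setminus\{0\}$, and $f\in\cB+\cL'$. Then the solution $w=e^{-i\tau\varrho}G_\tau(e^{i\tau\varrho}f)$ of $P_\tau w=f$ belongs to $\cB+\cL$.
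\end{lem}
\begin{proof}
The terms $e^{i\kappa z}a$ with $\kappa\ne0$ are removed by repeated division by $\kappa^2-\tau^2$, as in the previous proof. The resulting boundary values are those of an element of $\lambda^{-2}\cA$, whose Laplacian is in $\cA$. So we can assume $f\in\cL'$.

For large $r$ and $c\in C^\infty(\mathbb S^2)$, we have $P_\tau(r^{-j}c)=2i\tau(j-1)r^{-j-1}c+r^{-j-2}\tilde c$ with $\tilde c\in C^\infty(\mathbb S^2)$. Solving term by term for $j\ge2$ and summing, we can assume that $f$ decays rapidly with all its derivatives.

By (L4), $w$ is then bounded in $H^2_{\rm loc}\subset L^\infty_{\rm loc}$. Elliptic estimates on balls of radius $\lambda^{-1/2}$, and on fixed balls away from $\cR$, give the bounds on its derivatives. Near infinity, $e^{i\tau\varrho}w$ is the convolution of $e^{i\tau|x|}/4\pi|x|$ with a bounded Schwartz function. Expanding this kernel gives the behavior at infinity.
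\end{proof}

\section{Construction of an approximate cascade}\label{s:cascade}

Let $(n_k)$ be the Fibonacci sequence and $\mathsf g:=(1+\sqrt5)/2$. Set $\phi_k:=\phi_{n_k,0}$ and $\omega_k:=\omega_{n_k,0}$. Until \S\ref{ss:glue} we fix a large $k$, take $\lambda=n_k$, and relabel the modes $k,k+1,k+2$ as $1,2,3$. We write $\mathbf n=(n_1,n_2,n_3)$, $\omega=(\omega_1,\omega_2,\omega_3)$, and
$$
\bd:=(1,1,-1),\qquad\nu:=\bd\cdot\omega=\gamma+O(\lambda^{-1}).
$$
For fixed $\ell\in\Z^3$, we have $\ell\cdot\mathbf n=(\ell_1+\ell_3)n_1+(\ell_2+\ell_3)n_2$. Since $\mathsf g$ is irrational, $\ell\cdot\mathbf n=0$ if $\ell\in\Z\bd$, and $|\ell\cdot\mathbf n|\approx\lambda$ otherwise. The wave numbers are the $\ell\cdot\mathbf n$ with $\ell$ bounded.

\begin{lem}\label{nonres}
Fix $\ell\in\Z^3\setminus\Z\bd$ with $\ell_1+\ell_2+\ell_3=2j+1$ and $\ell\cdot\mathbf n>0$. If $\ell$ is not one of the basis vectors $e_1,e_2,e_3$, then $\tau=\ell\cdot\omega$ satisfies the hypotheses of Lemma \ref{high} (1).
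\end{lem}
\begin{proof}
By \eqref{gamma}, $\ell\cdot\mathbf n+(2j+1)\gamma=n+\gamma+(j,j)\cdot\beta$ for an integer $n=\ell\cdot\mathbf n+O(1)$. Let $j\ge0$. By \eqref{freq}, as $k\to\infty$,
$$
(\ell\cdot\mathbf n)(\tau-\omega_{n,(j,j)})\to P(0,0)\varkappa-P(j,j),\qquad\varkappa:=(\ell_1\mathsf g+\ell_2+\ell_3/\mathsf g)(\ell_1/\mathsf g+\ell_2+\ell_3\mathsf g).
$$
For $j\ge1$, the limit is nonzero by Assumption \ref{A3}. For $j=0$, it vanishes only if
$$\varkappa=|\ell|^2+3\ell_1\ell_3+\sqrt5\,\ell_2(\ell_1+\ell_3)=1 .$$
Then either $\ell_2=0$, $\ell_1+\ell_3=1$ and $\varkappa=1+\ell_1\ell_3$, or $\ell_1=-\ell_3$, $\ell_2=1$ and $\varkappa=1-\ell_1^2$. In both cases $\ell$ is a basis vector.
\end{proof}

\subsection{Three interacting modes}
Let $\zeta\in\mathbb C^3$ and $I_j:=|\zeta_j|^2$. We look for a solution $\Phi(\zeta(t-\varrho(x)),x)$, where
\begin{equation}\label{ode}
\dot\zeta_j=-i(\omega_j+\Lambda_j(I))\zeta_j
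\end{equation}
with complex polynomials $\Lambda_j$. Let $\cD$ be the real vector field on $\mathbb C^3$ defined by \eqref{ode}. The equation becomes
\begin{equation}\label{inv}
(1-|\nabla\varrho|^2)\cD^2\Phi+B\cD\Phi-\Delta\Phi+\Phi^5=0 .
\end{equation}
The \emph{type} of a monomial $\zeta^\alpha\bar\zeta^{\alpha'}$ is $\ell=\alpha-\alpha'$.

\begin{prop}\label{three}
Fix $N\ge2$. There are a real polynomial $\Phi=\sum_{p=0}^N\Phi_p$ in $(\zeta,\bar\zeta)$, with coefficients vanishing on $\partial\Omega$, and polynomials $\Lambda_j=\sum_{p=1}^N\Lambda_{j,p}$ in $I$, such that:
\begin{enumerate}
\item $\Phi_0=\sum_j(\zeta_j+\bar\zeta_j)\phi_j$, and $\Phi_p$ is homogeneous of degree $4p+1$. Its coefficients of type $\ell$ lie in $\lambda^{-1/2-2p}\cB$ if $\ell\notin\Z\bd$, and in $\lambda^{-1/2-2p}(\cB+\cL)$ otherwise.
\item $\Lambda_{j,p}$ is homogeneous of degree $2p$, with coefficients $O(\lambda^{-1-2p})$.
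\item The left side of \eqref{inv} has coefficients in $\lambda^{-2N}(\cB+\cL')$.
\item The polynomials $\Phi$ and $\zeta_j\Lambda_j$ constructed for $k$ and for $k+1$ agree when only their two common modes are nonzero.
\item For bounded $I\in[0,\infty)^3$,
\begin{equation}\label{fgr}
\im\Lambda_j(I)=-\bd_j\,\omega_j\,Q(I)\prod_{i\ne j}I_i+O(\lambda^{-7}),\qquad\text{where }Q(I)\approx\lambda^{-7}|I|^2 .
\end{equation}
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{The expansion.} Write $\cD=\sum\cD_p$, where $\cD_p$ comes from the $\Lambda_{j,p}$, and $\cD_0$ multiplies monomials of type $\ell$ by $-i\tau$ with $\tau=\ell\cdot\omega$. In degree $4p+1$, $p\ge1$, the coefficient $w$ of a monomial of type $\ell$ must solve
$$
P_\tau w=f\quad\text{if }\ell\ne\pm e_j,\qquad P_{\omega_j}w=f+2\omega_jc\,\phi_j\quad\text{if }\ell=e_j .
$$
In the second case the monomial is $\zeta_jI^{\alpha'}$, and $c$ is the coefficient of $I^{\alpha'}$ in $\Lambda_{j,p}$. The source $f$ is known from lower degrees. It is built from products of five $\Phi_{p_i}$ with $\sum p_i=p-1$, and from terms $\cD_{p'}\cD_{p''}\Phi_{p'''}$ and $B\cD_{p'}\Phi_{p''}$ of total order $p$. Since $\tau=O(\lambda)$, the induction hypothesis gives $f\in\lambda^{-1/2-2p}(\cB+\cL')$. If $\ell\notin\Z\bd$, each of these terms has a factor whose type is not in $\Z\bd$, so $f\in\lambda^{-1/2-2p}\cB$.

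It is enough to treat one of $\pm\ell$, the other being its conjugate. The sum $\ell_1+\ell_2+\ell_3$ is odd. So if $\ell\in\Z\bd$, then $\tau$ is an odd multiple of $\nu$, and we take the solution given by Lemma \ref{low}. If $\ell=e_j$, we set $c=-\omega_j\int f\phi_j$ and use Lemma \ref{high} (2). In the other cases we use Lemmas \ref{nonres} and \ref{high} (1). This proves (1) and (2), and the same count for the degrees above $4N+1$ proves (3).

The equation for a monomial involves only coefficients attached to its divisors. We can thus choose each coefficient once, for all the triples of consecutive modes that contain its variables. This gives (4).

\textbf{The imaginary part of $\Lambda_j$.} For $p=1$ the sources are real. So $\Lambda_{j,1}$ is real, and we choose the coefficients of $\Phi_1$ real, except for the types $\pm\bd$. Set $Z:=\zeta_1\zeta_2\bar\zeta_3$. The part of type $\bd$ of $\Phi_0^5$ is $Zf_I$, where
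$$f_I:=60\,\phi_1\phi_2\phi_3\sum_jI_j\phi_j^2 .$$
Near $\cR$, $\Phi_1$ is therefore the sum of a polynomial with real coefficients and of $(-iZ+i\bar Z)\im G_\nu f_I$.

In the equations of type $e_j$ for $p=2$, the only source with non-real coefficients is then the contribution of this last term to $5\Phi_0^4\Phi_1$. We have $5\Phi_0^4\bar\zeta_j\phi_j=\bar\zeta_j\partial_{\bar\zeta_j}\Phi_0^5$. Let $[\,\cdot\,]_0$ denote the part of type $0$. The formula for $c$ gives
$$
iI_j\im\Lambda_{j,2}=\omega_j\int\big[(-iZ+i\bar Z)\,\bar\zeta_j\partial_{\bar\zeta_j}\Phi_0^5\big]_0\im G_\nu f_I\,dx=-i\,\bd_j\,\omega_j|Z|^2Q(I),
$$
where $Q(I):=\int f_I\im G_\nu f_I\,dx$. For the last equality, note that $\bar\zeta_j\partial_{\bar\zeta_j}$ multiplies a monomial $\zeta^\alpha\bar\zeta^{\alpha'}$ of $Zf_I$ by $\alpha'_j$ and its conjugate by $\alpha_j$, and that $\alpha_j-\alpha_j'=\bd_j$. The terms with $p\ge3$ are $O(\lambda^{-7})$ by (2).

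\textbf{The size of $Q$.} To leading order, $\phi_j$ is a positive multiple of $\im E_j$, where $E_j:=e^{i\omega_jz}A_0(\omega_j^{1/2}y,z)$. The part of $\im E_1\im E_2\im E_3(\im E_j)^2$ with wave number zero is $\frac3{16}|E_j|^2\im(E_1E_2\overline{E_3})$. By \eqref{gauss},
$$
E_1E_2\overline{E_3}=p^3e^{i(\nu z-\vartheta)}\exp\big(-\omega_3\,y\cdot\im\Xi\,y+\tfrac i2\nu\,y\cdot\Xi y\big).
$$
Hence, as $k\to\infty$, $\lambda^{7/2}f_I$ converges weakly to a measure
$$
\mu_I=p_I(z)\sin(\gamma z-\vartheta(z))\,\delta_{y=0}\otimes dz\quad\text{on }\cR,
$$
where $p_I$ is linear in $I$ and positive when $I\in[0,\infty)^3\setminus\{0\}$. For such $I$ we have $\mu_I\ne0$, because $\gamma>\vartheta'(0)$.

By (L4), the quadratic forms $\lambda^7Q(I)$ converge to $\langle\im G_\gamma\mu_I,\mu_I\rangle\ge0$. If this limit were zero, $G_\gamma\mu_I$ would vanish near infinity, hence on the connected set $\Omega\setminus\cR$ by analyticity. Being in $L^2_{\rm loc}$, it would vanish identically, which contradicts $\mu_I\ne0$. We conclude by homogeneity and compactness.
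\end{proof}

\subsection{One stage of the cascade}
By \eqref{ode} and \eqref{fgr}, the $I_j$ solve a closed system
\begin{equation}\label{actions}
\dot I_j=2I_j\im\Lambda_j(I)=-2\bd_j\omega_jI_1I_2I_3Q(I)+O(\lambda^{-7})I_j .
\end{equation}
Fix $E>0$, and let $\mathcal K$ be the compact set of pairs $(X,X')$ such that $E/2\le X+X'\le2E$ and $1/5\le X/(X+X')\le2/5$.

\begin{lem}\label{stage}
Let $(X,X')\in\mathcal K$, and solve \eqref{actions} backwards from $I=(\lambda^{-4N},X,X')$. After a time $\approx\lambda^6\log\lambda$, $I_3$ reaches the value $\lambda^{-4N}$, and then
$$(I_1,I_2)=(\mathsf g^{-2}X',\,X+\mathsf g^{-1}X')+O(\lambda^{-1/2}).$$
In the meantime, $I_1+I_2+I_3=X+X'+O(\lambda^{-1/2})$.
\end{lem}
\begin{proof}
The quantities $I_1/\omega_1+I_3/\omega_3$ and $I_2/\omega_2+I_3/\omega_3$ have logarithmic derivative $O(\lambda^{-7})$. During a time $\lambda^6\log^2\lambda$, they are thus constant up to factors $1+O(\lambda^{-1/2})$. It follows that $I_1+I_3\approx1$ and $I_2\approx1$, and that $\sum I_j$ is constant up to $O(\lambda^{-1/2})$. Therefore
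$$
\frac d{ds}\log\frac{I_3}{I_1}=2I_2Q(I)(\omega_3I_1+\omega_1I_3)+O(\lambda^{-7})\approx\lambda^{-6},
$$
which gives the duration. The two almost conserved quantities give the values of $I_1$ and $I_2$.
\end{proof}

\subsection{Gluing the stages}\label{ss:glue}
We return to the original labels. Up to a small error, the map of Lemma \ref{stage} preserves $X+X'$ and sends the ratio $X/(X+X')$ from $[0.2,0.4]$ into $[0.22,0.31]$. Moreover $\sum n_k^{-1/2}<\infty$. Let $k_0$ be large. Starting at a stage $k_1>k_0$ from $(0.3E,0.7E)$, we can thus iterate this map down to the stage $k_0$ without leaving $\mathcal K$.

Let $k_1\to\infty$ and extract diagonally. We obtain times $0=s_{k_0}<s_{k_0+1}<\cdots$, with $s_{k+1}-s_k\approx n_k^6\log n_k$, and on each $[s_k,s_{k+1}]$ a solution $(I_k,I_{k+1},I_{k+2})$ of \eqref{actions} such that
$$
I_{k+2}(s_k)=I_k(s_{k+1})=n_k^{-4N},\qquad I_k+I_{k+1}+I_{k+2}=E+O(n_k^{-1/2}).
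$$
At $s_{k+1}$, the values of $I_{k+1}$ and $I_{k+2}$ agree with those of the next stage.

We now modify the moduli $\sqrt{I_j}$. Extend the stage $k$ to $[s_k-1,s_{k+1}+1]$. Multiply $\sqrt{I_{k+2}}$ by a cut-off equal to $0$ for $s\le s_k+1$ and to $1$ for $s\ge s_k+2$. Cut off $\sqrt{I_k}$ in the symmetric way near $s_{k+1}$. On $[s_k-1,s_k+1]$, $k>k_0$, only the modes $k$ and $k+1$ remain. By Proposition \ref{three} (4), the two adjacent stages differ there by $O(n_k^{-2N})$, with all derivatives. We patch them with a partition of unity, and call $\mu_j(s)$ the resulting smooth moduli. Finally, we set
$$
\zeta_j(s):=\mu_j(s)\exp\Big(-i\int^s\big(\omega_j+\re\Lambda_j(\mu^2)\big)\Big).
$$
On $[s_k,s_{k+1}]$, $\zeta$ solves \eqref{ode} up to an error whose $i$-th derivative is $O(n_k^{i-2N})$. Define, for $t\ge0$,
\begin{equation}\label{defU}
U(t,x):=\Phi\big(\zeta(t-\varrho(x)),x\big)\quad\text{if }t-\varrho(x)\in[s_k,s_{k+1}],
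\end{equation}
where $\Phi$ is the polynomial of the stage $k$, and $U:=0$ if $t<\varrho(x)$.

\begin{prop}\label{approx}
Let $T:=n_{k_0}^6\log n_{k_0}$. Given $M,\eta>0$, we can choose $N$ so that $U$ satisfies the hypotheses of Theorem \ref{shadow} for all large $k_0$.
\end{prop}
\begin{proof}
By Proposition \ref{three} (4), $U$ is smooth at the junctions. Away from the tube, only the monomials of type in $\Z\bd$ contribute, and they contain all three variables. So $U$ vanishes there when $t-\varrho(x)\le1$. In particular, $U$ is smooth and vanishes for $|x|\ge t+R$.

When $t-\varrho(x)\in[s_k,s_{k+1}]$, we have $\mathsf w\approx\lambda^6\log\lambda$ with $\lambda=n_k$. Proposition \ref{three} gives
$$
|U|\lesssim\lambda^{-1/2}\jx^{-1},\qquad|\partial_tU|\lesssim\lambda^{1/2}\jx^{-1},\qquad|g|+|\partial_tg|\lesssim\lambda^{4-2N}\jx^{-3}.
$$
For the last bound, note that the error in \eqref{ode} is multiplied by terms in which $\Phi$ appears through $B\Phi$ or with the compactly supported factor $1-|\nabla\varrho|^2$. Any integer $N\ge4M+2$ is suitable.
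\end{proof}

\section{Concentrating waves as point sources}\label{s:point}

\begin{lem}\label{profile}
Let $\mathcal O\subset\mathbb S^2$ be a small open cap. There is a smooth real solution $W_0$ of $\Box W_0=0$ in $\R^{1+3}$ with $\iint W_0^5=1$, such that
\begin{equation}\label{decay}
|W_0(t,x)|\lesssim\jx^{-1}\mathbf 1_{||t|-|x||\le1}\mathbf 1_{x/|x|\in\pm\mathcal O}+\jx^{-15}\mathbf 1_{|t|\le|x|+1}.
\end{equation}
The same bound holds for the derivatives of $W_0$, and for a primitive of $W_0$ in $t$.
\end{lem}
\begin{proof}
Take $0\le b\in C_c^\infty(\mathcal O)$, and an even real $\chi_*\in C_c^\infty(-\frac12,\frac12)$, both nonzero. Set $F:=(-\partial_s^2)^{10}(\chi_**\chi_*)$ and
$$
W_0(t,x):=\int_{\mathbb S^2}F(t-x\cdot\xi)b(\xi)\,d\xi=\int_{-1}^1F(t-|x|\mu)\,\tilde b(\mu,x/|x|)\,d\mu .
$$
Here $\tilde b$ is the integral of $b$ over a circle. It is smooth up to $\mu=\pm1$, and vanishes near $\mu=\pm1$ unless $\pm x/|x|\in\mathcal O$. Fifteen integrations by parts give \eqref{decay}. The derivatives and the primitive have the same form.

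By \eqref{decay}, $W_0^2$ and $W_0^3$ belong to $L^2(\R^4)$. As $\hat F\ge0$, their Fourier transforms are convolution powers of a positive measure on the light cone, hence nonnegative. Consider the sums of two non-collinear forward null vectors with directions in $\{b>0\}$. They form an open set, and each of them is also a sum of three such vectors. The sum maps are submersions at non-collinear tuples, and $\hat F>0$ almost everywhere. So both Fourier transforms are positive almost everywhere on this open set. By Plancherel's theorem $\iint W_0^5>0$, and we normalize.
\end{proof}

Let $K$ be as in Lemma \ref{control}, and let $K'$ be a compact neighborhood of $K$ disjoint from both convex hulls. Through each $x\in K'$ pass two planes, one missing each hull, and hence a line missing both. By compactness, there is $c>0$ such that each $x\in K'$ is the vertex of a double cone of aperture $c$ lying at distance at least $c$ from the hulls. We fix $W_0$ for a cap of this aperture. We also fix a cut-off $\chi$, equal to $0$ near $\Theta$ and to $1$ at distance at least $c/2$ from the hulls.

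The remaining parameters depend on a large number $S$ and on a large exponent $a$, to be chosen:
\begin{equation}\label{param}
\begin{gathered}
\epsilon:=S^{-a},\qquad h:=\epsilon^{12},\qquad\delta:=S^{110}\epsilon^{23},\qquad\theta:=\frac1{12a},\\
\Gamma:=\Gamma(2S),\qquad m:=1+S^2e^{t-|x|-2S}.
\end{gathered}
\end{equation}
We write $X\lesssim_*Y$ if $X\le CS^CY$, with $C$ independent of $S$ and $a$. For a space-time norm $\mathcal X$, we set
$$
\|v\|_{\mathcal X,\theta}:=\|v\|_{\mathcal X}+\sup_{0<\tau\le1}\tau^{-\theta}\|v(\cdot+\tau)-v\|_{\mathcal X}.
$$
Note that $h^{-\theta}=S$. Functions may be complex-valued from now on.

\begin{prop}\label{source}
Let $f\in L^\infty L^2$ be supported in $\Gamma\cap\{x\in K\}$, with $\|mJf\|_{L^2L^2}<\delta$. For large $S$, there is a function $W$, supported in $\Gamma$ and vanishing near $\Theta$, which depends holomorphically on $f$, is real if $f$ is, and satisfies
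\begin{gather}
\|W\|_{\St,\theta}\lesssim_*\epsilon,\quad\|W\|_{L^\infty L^2}\lesssim_*\epsilon^{13},\quad\|W\|^4_{L^4L^4}\lesssim_*\epsilon^{28},\quad\|W\|^4_{L^4L^8}\lesssim_*\epsilon^{10},\label{W1}\\
\|\Box W\|_{L^1L^2,\theta}+\|\Box W\|_*\lesssim_*\epsilon^{25},\label{W2}\\
\|W^5+f\|_*\le CS^{-2}\|mJf\|_{L^2L^2}+CS^{-5/2}\delta+CS^C\epsilon^{25}.\label{W3}
\end{gather}
Moreover $W=\partial_t\widetilde W$, where $\widetilde W$ is supported in $\Gamma$ and $\|\widetilde W\|_{L^\infty L^2}\lesssim_*\epsilon^{25}$.
\end{prop}
\begin{proof}
\textbf{Smoothing.} For a test function $\varphi$, we have $\iint f\varphi=\iint Jf\,(1+\partial_t)\varphi$. The part of $Jf$ in $\{t>2S-3R\}$ lives on a time interval of bounded length, where $m\gtrsim S^2$. It contributes $O(S^{-2}\|mJf\|_{L^2L^2})$.

Let $f_1$ be the remaining part of $Jf$, extended by zero to $t<0$. Convolve $f_1$ with a standard mollifier of $\R^4$ at scale $S^{-3}$, apply $1-\partial_t$, and call the result $f^\sharp$. The gradient of $(1+\partial_t)\varphi$ is bounded in $L^\infty L^2$. Therefore
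\begin{equation}\label{sharp}
\|f-f^\sharp\|_*\lesssim S^{-2}\|mJf\|_{L^2L^2}+S^{-5/2}\delta,\qquad\|f^\sharp\|_{L^\infty}\lesssim S^9\delta .
\end{equation}

\textbf{Definition of $W$.} Fix $O(S^{121})$ essentially disjoint cubes $\mathsf Q$ of side $S^{-30}$, contained in $[-2,2S-3R+2]\times K'$, which cover the supports of all possible $f^\sharp$. Set $c_{\mathsf Q}:=\int_{\mathsf Q}f^\sharp$. By \eqref{sharp}, $|c_{\mathsf Q}|\le\int_{\mathsf Q}|f^\sharp|\le\epsilon^{23}/2$.

In each cube we fix two points, with all the time coordinates at mutual distance at least $S^{-200}$. We give them the amplitudes $(1-c_{\mathsf Q}\epsilon^{-23})^{1/5}$ and $-1$. To such a point $X_j=(t_j,x_j)$, with amplitude $a_j$, we attach
$$
W_j(t,x):=a_j\,\epsilon h^{-1/2}W_0\Big(\frac{t-t_j}h,\frac{O_j(x-x_j)}h\Big),
$$
where the rotation $O_j$ sends the double cone chosen at $x_j$ onto the one over $\pm\mathcal O$. We set $W:=\chi\sum_jW_j$.

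By \eqref{decay}, $W_j$ is supported in $t-|x|\le t_j+|x_j|+h\le2S$. Moreover $\|W_0(t)\|_{L^p}\lesssim\langle t\rangle^{-1+2/p}$ for $p\ge2$. Scaling then gives \eqref{W1} and the statement on $\widetilde W$. Where $\chi\neq1$, the $W_j$ and their derivatives of order at most two are $O(h^{12})$. This gives \eqref{W2}, and allows us to ignore $\chi$ in \eqref{W3}.

\textbf{The fifth power.} We have $|(\sum W_j)^5-\sum W_j^5|\lesssim_*\sum_{j\ne j'}|W_j|^4|W_{j'}|$. At each time, $|t-t_{j'}|$ or $|t-t_j|$ is at least $S^{-200}/2$. In the first case we use
$$\|W_{j'}(t)\|_{L^\infty}\lesssim_*\epsilon h^{1/2},\qquad\|W_j\|_{L^4L^4}^4\lesssim\epsilon^4h^2 .$$
In the second case we use
$$\|W_j(t)\|^4_{L^8}\lesssim\epsilon^4h^{5/2}|t-t_j|^{-3},\qquad\|W_{j'}(t)\|_{L^2}\lesssim\epsilon h .$$
So the cross terms are $\lesssim_*\epsilon^5h^{5/2}=\epsilon^{35}$ in $L^1L^1$.

Next, $\epsilon^5h^{3/2}=\epsilon^{23}$, the function $(|t|+|x|)^{1/2}W_0^5$ is integrable, and $\varphi$ is $\frac12$-H\"older. Hence
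$$\iint W_j^5\varphi=a_j^5\epsilon^{23}\varphi(X_j)+O(\epsilon^{29}).$$
For the two points of a cube, the numbers $a_j^5\epsilon^{23}$ add up to $-c_{\mathsf Q}$. Their main terms thus cancel $\int_{\mathsf Q}f^\sharp\varphi$ up to $O(\epsilon^{23}S^{-15})$. The sum of these errors over the cubes is $O(S^{106}\epsilon^{23})=O(S^{-4}\delta)$. Together with \eqref{sharp}, this proves \eqref{W3}.
\end{proof}

\section{Shadowing}\label{s:shadow}

We now prove Theorem \ref{shadow}. We will fix $a$ large and $\eta$ small, set $M:=125a+5$, and then take $T_0$ large. We write $o(1)$ for quantities which tend to zero as $T\to\infty$, uniformly in the index $k$ below. Since $a$ is large, $X\lesssim_*\epsilon^{1/4}$ implies $X=o(1)$.

\subsection{Set-up}
Let $S_k:=T^{5^k}$, $k\ge0$. The parameters \eqref{param} associated with $S=S_k$ carry the index $k$, which we drop when $k$ is fixed. With a partition of unity in $t-|x|$, write $g=\sum g_k$, where $g_k$ is supported in $\{-R\le t-|x|\le S_k\}$ and
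$$|g_k|+|\partial_tg_k|\lesssim S_k^{-M/5}\jx^{-3}.$$
Integrating over this support, we get
\begin{equation}\label{gk}
\|m\jx g_k\|_{L^2L^2}+\|g_k\|_{L^1L^2,\theta}+\|g_k\|_{L^1L^{6/5}}\lesssim S^{1-M/5}=\epsilon^{25}.
\end{equation}
We look for
$$u=U+\sum_{k\ge0}p_k,\qquad p_k=W_k+v_k,$$
where $p_k$ is supported in $\Gamma_k$, vanishes on $\partial\Omega$, and solves
\begin{equation}\label{pk}
\Box p_k=-g_k-N_k,\qquad N_k:=(U+Z_k+p_k)^5-(U+Z_k)^5,\qquad Z_k:=\sum_{k'>k}p_{k'} .
\end{equation}
Summing these equations over $k$ gives $\Box u=-u^5$.

Let $\mathbf X$ be the complex Banach space of sequences $(v_k)$, with $\vec v_k\in C([0,\infty),\Hu)$ supported in $\Gamma_k$, normed by
$$
\sup_k\max\Big(\delta_k^{-1}\|m_k\jx^{-2}Jv_k\|_{L^2L^2},\ \epsilon_k^{-27/2}\|v_k\|_{L^\infty L^2},\ \epsilon_k^{-9/2}\|v_k\|_{\St,\theta}\Big).
$$
Take $(v_k)$ in the open unit ball, and set $V:=5U^4$ and
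$$A_k:=-g_k-Vv_k .$$
Since $J(Vv)=VJv+J(\partial_tV\,Jv)$ and $m$ is increasing in $t$, \eqref{hyp} and \eqref{gk} give
\begin{equation}\label{Ak}
\|m\jx JA_k\|_{L^2L^2}\le(C\eta+o(1))\delta .
\end{equation}
Here and below, the constant in front of $\eta$ depends only on $\Omega$. By Lemma \ref{control},
\begin{equation}\label{CA}
\|mJ\cC A_k\|_{L^2L^2}+\|m\jx^{-2}J\cG(A_k+\cC A_k)\|_{L^2L^2}\le(C\eta+o(1))\delta .
\end{equation}
For small $\eta$, we can therefore define $W_k$ by Proposition \ref{source} with $f=\cC A_k$. We then set
$$
\Psi(v)_k:=\cG(A_k+B_k),\qquad B_k:=Vv_k-N_k-\Box W_k .
$$
Both $A_k$ and $B_k$ are supported in $\Gamma_k$. A fixed point of $\Psi$ solves \eqref{pk}.

\begin{lem}\label{ball}
$\Psi$ maps the open unit ball of $\mathbf X$ into the ball of radius $C\eta+o(1)$.
\end{lem}
\begin{proof}
Fix $k$ and drop it from the notation. Since $\epsilon_{k+1}=\epsilon_k^5$, \eqref{W1} shows that $Z$ obeys the same bounds as $v$:
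\begin{equation}\label{vZ}
\|v\|_{\St,\theta}+\|Z\|_{\St,\theta}\lesssim\epsilon^{9/2},\qquad\|v\|_{L^\infty L^2}+\|Z\|_{L^\infty L^2}\lesssim\epsilon^{27/2}.
\end{equation}
We will also use that $|x|\ge t-2S$ on $\Gamma$, so that $\jx^{-2}\mathbf 1_\Gamma$ has norm $O(S)$ in $L^1L^\infty$.

\textbf{Step 1: the Strichartz norm.} Let $q$ be one of the functions $W,v,Z$, or one of their quotients $\tau^{-\theta}(q(\cdot+\tau)-q)$. Then
$$\|q\|_{L^5L^{10}}\lesssim_*\epsilon,\qquad\|q\|_{L^\infty L^2}\lesssim_*\epsilon^5 .$$
For the quotients, the second bound follows by interpolating between the bounds on $q$ and $\partial_tq$ in $L^\infty L^2$. On $\Gamma$, $U$ and its quotients are $O(S\jx^{-1})$. Each monomial of $N$, or of a quotient of $N$, is supported in $\Gamma$. It is therefore $\lesssim_*\mathbf 1_\Gamma\sum(\jx^{-4}|q|+|q|^5)$, where the sum runs over a bounded number of such functions $q$ and their shifts. Thus
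\begin{equation}\label{Nk}
\|N\|_{L^1L^2,\theta}\lesssim_*\epsilon^5 .
\end{equation}
With \eqref{stri}, \eqref{W2} and \eqref{gk}, this gives $\|\Psi(v)\|_{\St,\theta}\lesssim_*\epsilon^5$.

\textbf{Step 2: $B$ is close to the control $\cC A$.} Let $q:=|v|+|Z|$. By Young's inequality,
$$
|N-Vv-VW-W^5|\lesssim\mathbf 1_\Gamma\big(|U|^3(|W|^2+q^2)+|U||W|^4+q|W|^4+q^5\big).
$$
By \eqref{W1} and \eqref{vZ},
\begin{align*}
\|\mathbf 1_\Gamma U^3(|W|^2+q^2)\|_{L^1L^1}+\|UW^4\|_{L^1L^1}&\lesssim_*\epsilon^{26},\\
\|qW^4\|_{L^1L^1}\le\|q\|_{L^\infty L^2}\|W\|_{L^4L^8}^4&\lesssim_*\epsilon^{47/2},\\
\|q^5\|_{L^1L^{6/5}}\le\|q\|_{L^\infty L^2}\|q\|^4_{L^4L^{12}}&\lesssim\epsilon^{63/2}.
\end{align*}
Moreover $\iint VW\varphi=-\iint\widetilde W\partial_t(V\varphi)$, so $\|VW\|_*\lesssim_*\epsilon^{25}$. With \eqref{W2}, we obtain $\|B+W^5\|_*\lesssim_*\epsilon^{47/2}$. Now \eqref{W3} and \eqref{CA} give
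\begin{equation}\label{BCA}
\|B-\cC A\|_*\le(C\eta+o(1))S^{-2}\delta .
\end{equation}

\textbf{Step 3: the weighted norm.} Write $\Psi(v)=\cG(A+\cC A)+\cG(B-\cC A)$. The first term is estimated by \eqref{CA}. For the second, $m\jx^{-2}\mathbf 1_\Gamma$ has norm $O(S^2)$ in $L^2L^\infty$. So Lemma \ref{weak} and \eqref{BCA} give
$$\|m\jx^{-2}J\Psi(v)\|_{L^2L^2}\le(C\eta+o(1))\delta .$$

\textbf{Step 4: the $L^2$ norm.} For a test function $\varphi$,
$$
\Big|\iint Vv\varphi\Big|=\Big|\iint Jv\,(1+\partial_t)(V\varphi)\Big|\lesssim\delta\,\big\|\mathbf 1_\Gamma\jx^{-2}(|\varphi|+|\partial_t\varphi|)\big\|_{L^2L^2}\lesssim S\delta .
$$
Here we used that $\jx^{-2}\mathbf 1_\Gamma$ has norm $O(S)$ in $L^2L^3$ and in $L^2L^\infty$. In the same way, \eqref{CA} gives $\|\cC A\|_*\lesssim S\delta$. With \eqref{gk} and \eqref{BCA}, we get $\|A+B\|_*\lesssim S\delta$. By Lemma \ref{weak}, $\|J\Psi(v)\|_{L^\infty L^2}\lesssim_*\epsilon^{23}$.

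Averaging the identity $w=Jw-\partial_tJw$ over $[t,t+\tau]$, $\tau\le1$, gives
$$\|w\|_{L^\infty L^2}\lesssim\tau^{-1}\|Jw\|_{L^\infty L^2}+\tau\|\partial_tw\|_{L^\infty L^2}.$$
Taking $\tau=\epsilon^9$ and using Step 1, we conclude that $\|\Psi(v)\|_{L^\infty L^2}\lesssim_*\epsilon^{14}$.
\end{proof}

\subsection{End of the proof of Theorem \ref{shadow}}
Choose $\eta$ and $T_0$ so that the radius in Lemma \ref{ball} is at most $1/4$. Each component of $\Psi$ is holomorphic. As in \cite{EH}, Cauchy's inequality on complex lines shows that $\Psi$ is $\frac13$-Lipschitz on the closed ball of radius $1/4$, which it preserves. It also preserves real sequences, so it has a real fixed point.

By \eqref{W1} and \eqref{vZ}, $\|p_k\|_{\St,\theta}\lesssim_*\epsilon_k$. The series defining $u$ therefore converges, and $u$ is a solution of \eqref{NLW} in $C([0,\infty),\Hu)\cap L^5_{\rm loc}L^{10}$. Each $p_k$ vanishes for $|x|<t-2S_k$, so $\nabla_{t,x}(u-U)(t)\to0$ in $L^2_{\rm loc}(\overline\Omega)$.

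It remains to estimate $p_k$ in $\Hu^{\sigma_0}$. Let $F:=\Box p_k$. By \eqref{gk} and \eqref{Nk}, for $\tau\le1$,
$$
\int_t^{t+\tau}\|F(t')\|_{L^2}\,dt'=\int_t^\infty\big(\|F(t')\|_{L^2}-\|F(t'+\tau)\|_{L^2}\big)\,dt'\lesssim_*\tau^\theta\epsilon_k^5 .
$$
Let $S_\Omega$ be the linear group on $\Hu$. Duhamel's formula and the bound on $\|p_k\|_{\St,\theta}$ give $\|(S_\Omega(\tau)-1)\vec p_k(t)\|_\Hu\lesssim_*\tau^\theta\epsilon_k$. By the spectral theorem,
$$\|\vec p_k(t)\|_{\Hu^{\theta/2}}\le C_aS_k^C\epsilon_k\le S_k^{-2}.$$
Summing over $k$ proves the theorem with $\sigma_0=\theta/2$.\qed

\section{Proof of Theorem \ref{main}}\label{s:main}

Let $U$ be defined by \eqref{defU} with $k_0$ large, and let $u$ be given by Proposition \ref{approx} and Theorem \ref{shadow}. For $t\in[s_k,s_{k+1}]$, set $\lambda=n_k$ and
$$
\vec b(t):=\sum_{j=k}^{k+2}\big(2\re\zeta_j(t)\,\phi_j,\ 2\omega_j\im\zeta_j(t)\,\phi_j\big).
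$$
For large $t$, we have $\lambda\approx(t/\log t)^{1/6}$. The quasimodes are orthogonal up to $O(\lambda^{-\infty})$, since their frequencies are far apart. By their normalization,
$$\tfrac12\|\vec b(t)\|_\Hu^2=\sum|\zeta_j|^2+O(\lambda^{-\infty})=E+O(\lambda^{-1/2}).$$
By Proposition \ref{three} (1), $\vec U(t)-\vec b(t)$ is $O(\lambda^{-2})$ in the energy norm on bounded sets. So $\vec u(t)-\vec b(t)\to0$ in the energy norm on bounded sets. As $\vec b(t)$ concentrates on $\cR$ and tends weakly to zero, (1) and (2) follow.

At $t=0$, $U$ is supported in the tube and is $O(n_{k_0}^{-1/2})$. Hence $\mathscr E(\vec u)\to E$ as $k_0\to\infty$.

We turn to (3). We have $\langle\vec u(t),\vec b(t)\rangle_\Hu\to2E$, and $\|\langle D\rangle^{-\sigma}\vec b(t)\|_\Hu\lesssim\lambda^{-\sigma}$ because the $\phi_j$ are quasimodes. So $\|\vec u(t)\|_{\Hu^\sigma}\gtrsim\lambda^\sigma$.

Conversely, $\vec U(t)$ is bounded in $\Hu$, because $\vec u(t)$ is. On $B(0,R)$, the second derivatives of $U$ are $O(\lambda)$ in $L^2$. Outside this ball, only the monomials of type in $\Z\bd$ are present, and their time derivatives are bounded. The wave emitted during the stage $k'\le k$ thus has derivatives $O(n_{k'}^{-5/2}|x|^{-1})$, in a shell of width $O(n_{k'}^6\log n_{k'})$. Summing over $k'$, we get $\|\vec U(t)\|_{\Hu^1}\lesssim\lambda$. By interpolation $\|\vec U(t)\|_{\Hu^\sigma}\lesssim\lambda^\sigma$, and Theorem \ref{shadow} transfers this bound to $u$ for $\sigma\le\sigma_0$.

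Finally, the local energy of a linear solution tends to zero \cite{LP}. By (1), $u$ does not scatter.\qed

\section{Geometric facts}\label{s:geo}

\begin{prop}\label{generic}
Assumption \ref{A2} holds for almost every $(K_0,K_1)$ such that $\cR$ is elliptic. If it holds, then whatever the other Taylor coefficients of $\psi_0$ and $\psi_1$, Assumption \ref{A3} holds for almost every value of the quartic part of $\psi_0$.
\end{prop}
\begin{proof}
The sum and the product of $\cos2\pi\beta_1$ and $\cos2\pi\beta_2$ are polynomials in the entries of $K_0$ and $K_1$. This map to $\R^2$ has rank two at the diagonal examples of the introduction, hence almost everywhere. The preimage of a null set is therefore null, and the pairs $\beta$ which violate Assumption \ref{A2} form a null set.

By Lemma \ref{quasi}, $P(j,j)$ is an affine function of the quartic part $\Pi$ of $\psi_0$, with linear part $\mathfrak l_j(\Pi)=\pi^{-1}\int\Pi h_{(j,j)}^2$. In the coordinates $Y'$ of Section \ref{s:beams}, the moments of the Hermite functions give
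$$
\pi\,\mathfrak l_j(Y_1'^4)=\tfrac34(2j^2+2j+1),\qquad\pi\,\mathfrak l_j(Y_1'^2Y_2'^2)=\tfrac14(2j+1)^2 .
$$
So $\mathfrak l_0$ and $\mathfrak l_j$ are linearly independent for $j\ge1$. Assumption \ref{A3} thus excludes only countably many hyperplanes.
\end{proof}

\begin{prop}\label{examples}
Let $\alpha<1$. Every pair of disjoint smooth strictly convex obstacles is a limit in $C^{1,\alpha}$ of pairs of smooth obstacles satisfying Assumptions \ref{A1}, \ref{A2} and \ref{A3}.
\end{prop}
\begin{proof}
Let $\cR$ be the shortest segment between the obstacles. By Proposition \ref{generic}, there are polynomials $\tilde\psi_0,\tilde\psi_1$, vanishing to second order at $0$, which satisfy Assumptions \ref{A2} and \ref{A3}. Replace $\psi_j$ by $\psi_j+\tilde\chi(y/r)(\tilde\psi_j-\psi_j)$, where $\tilde\chi\in C_c^\infty(\R^2)$ equals $1$ near $0$. This perturbation is $O(r^{1-\alpha})$ in $C^{1,\alpha}$. For small $r$, the new obstacles are still star-shaped, and their convex hulls are still disjoint.
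\end{proof}

\end{document}
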